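\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\a{\alpha}
\def\b{\beta}

\title[Heat kernel on Sierpi\'nski gaskets]
{Genuinely sharp heat kernel bounds on Sierpi\'nski gaskets \\ via a three-times inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the heat kernel of the Sierpi\'nski gasket up to multiplicative constants, for all times and all pairs of points. We do the same for gaskets of every dimension and level. The proof rests on a three-times inequality, valid for every heat kernel with two-sided Gaussian or sub-Gaussian bounds, which turns sharp estimates of the Green function into sharp estimates of the heat kernel. We also show that the resulting formula holds on all complete manifolds of non-negative Ricci curvature.
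\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $K$ be the Sierpi\'nski gasket with $b\ge 3$ corners and level $\ell\ge 2$. The classical gasket is the case $b=3$, $\ell=2$. Denote by $d=d(x,y)$ the geodesic distance in $K$, by $\a$ and $\b$ the Hausdorff and walk dimensions, and by $p_t(x,y)$ the heat kernel. These objects are described in Section \ref{sec:pre}. With
\begin{equation}\label{N}
N=N_t(x,y):=\big(d(x,y)^{\b}/t\big)^{1/(\b-1)},
\end{equation}
the fundamental estimate of Barlow and Perkins \cite{BP}, extended in \cite{Ku1,BH}, reads
\begin{equation}\label{BP}
C^{-1}t^{-\a/\b}e^{-CN}\le p_t(x,y)\le C\,t^{-\a/\b}e^{-N/C},\qquad 0<t\le 1 .
\end{equation}
For $t\ge1$ the kernel stays between two positive constants.

In the language of Nowak, Sj\"ogren and Szarek \cite{NSS1,NSS2}, the bounds \eqref{BP} are only \emph{qualitatively sharp}, since the ratio of the two sides grows exponentially with $N$. Bounds are \emph{genuinely sharp} when this ratio is constant. Such bounds are known in few settings. Among them are hyperbolic and other non-compact symmetric spaces \cite{DM,AO}, compact symmetric spaces of rank one \cite{NSS1} and Euclidean balls \cite{MS}. The Jacobi setting was completed in \cite{NSS2}, and later developments include \cite{NPS,Pl,Han}. The proofs exploit special structure, such as the product formula for Jacobi polynomials in \cite{NSS2}.

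This paper gives a general way of passing from qualitatively to genuinely sharp bounds, and applies it to fractals. Let $T$ be the time that Brownian motion in $K$, started at a corner, needs to reach another corner. Put $\tau=\ell^\b$ and
\begin{equation}\label{Lambda}
\Lambda(\lambda)=-\lim_{n\to\infty}\ell^{-n}\log \mathbb E\, e^{-\tau^n\lambda T},
\qquad
L(v)=\sup_{\lambda>0}\big[v\Lambda(\lambda)-\lambda\big].
\end{equation}
For $x\ne y$ define
$$
Z_t(x,y)=t^{-\a/\b}\,(1+N)^{\a/\b-1/2}\;J_{\lambda}(x,y)\;\exp\Big(-t\,L\Big(\frac{d(x,y)}{t}\Big)\Big),
$$
where $\lambda$ is the unique solution of $\Lambda'(\lambda)=t/d(x,y)$. Set also $Z_t(x,x)=t^{-\a/\b}$. The factor $J_\lambda$ is the explicit sum \eqref{J} of $b^2$ terms, a weighted count of geodesics. When $\ell=2$ one has $1\le J_\lambda\le b^2$, and this factor can be dropped.

\begin{bigthm}\label{thm:main}
Let $b\ge3$ and $\ell\ge2$. There is a constant $C=C(b,\ell)$ such that
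$$
C^{-1}Z_t(x,y)\le p_t(x,y)\le C\,Z_t(x,y),\qquad x,y\in K,\quad 0<t\le1 .
$$
In particular, the heat kernel of the classical gasket is comparable to
$$
t^{-\log3/\log5}\,(1+N)^{\log3/\log5-1/2}\,e^{-tL(d(x,y)/t)}.
$$
\end{bigthm}

The closest earlier result is due to Kumagai \cite{Ku2}, see also \cite{BK} and the survey \cite{ACK}. He found the leading term of $\log p_t(x,y)$ for fixed $x,y$ as $t\to0$. He also showed that on the classical gasket this term is $-N$ times a non-constant log-periodic function of $d/t$. So the exponent in Theorem \ref{thm:main} is his, and no bound with a single constant in front of $N$ can be genuinely sharp. His result determines the kernel up to a factor $e^{o(N)}$. Theorem \ref{thm:main} identifies that factor, uniformly in $x,y,t$. We know of no earlier genuinely sharp bound for a diffusion with walk dimension $\b>2$.

Two further results are related. The variable $T$ is the limit of a branching process, and the asymptotics of its density at $0$ were found by Fleischmann and Wachtel \cite{FW}. By Kajino's theorem \cite{Ka}, the ratio $p_t/Z_t$ need not converge as $t\to0$, even on the diagonal.

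Our method applies to any heat kernel satisfying the general form (Q) of \eqref{BP}, stated in Section \ref{sec:pre}. Examples come from uniformly elliptic operators \cite{Ar}, manifolds of non-negative Ricci curvature \cite{LY}, Jacobi operators with arbitrary parameters greater than $-1$ \cite{CKP} and Sierpi\'nski carpets \cite{BB}. Consider the Green function and the saddle point expression
$$
G_\lambda(x,y)=\int_0^\infty e^{-\lambda s}p_s(x,y)\,ds,\qquad
\mathcal S_t(x,y)=\frac1\sigma\,\inf_{\lambda>0}e^{\lambda t}G_\lambda(x,y),\qquad \sigma:=\frac{t}{\sqrt{1+N}} .
$$

\begin{bigthm}\label{thm:red}
Assume {\rm(Q)}. The following statements hold, with constants depending only on those in {\rm(Q)} and, in {\rm(b)}, on $B$.
\begin{itemize}
\item[(a)] $p_t(x,y)\le C\,\mathcal S_t(x,y)$ for all $t,x,y$.
\item[(b)] Let $B\ge1$ and $N\ge N_B$. Suppose that $\lambda>1/\sigma$ satisfies
\begin{equation}\label{stat}
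e^{\nu t}G_\nu(x,y)\le B\,e^{\lambda t}G_\lambda(x,y)\qquad\text{for both}\quad \nu=\lambda\pm1/\sigma .
\end{equation}
Then $p_t(x,y)\ge c_B\,\sigma^{-1}e^{\lambda t}G_\lambda(x,y)\ge c_B\,\mathcal S_t(x,y)$.
\item[(c)] If $N_{t_0}(x,y)\ge C$, then $p_t(x,y)\ge c\,\mathcal S_t(x,y)$ for a set of $t\in[t_0/C,Ct_0]$ of measure at least $c\,t_0$.
\end{itemize}
\end{bigthm}

Thus (a) is a universal upper bound. By (c) it is attained, up to a constant, in every such space, for every pair of distinct points and at every small time scale. By (b), a sharp estimate of $G_\lambda$ that varies regularly with $\lambda$ gives a genuinely sharp estimate of $p_t$. Only real $\lambda$ and bounds up to constants are needed, in contrast with the classical saddle point method \cite{Da}. For $\b=2$, an optimal universal upper bound in terms of the distance is due to Sikora \cite{Si}.

Under a curvature assumption, no hypothesis on $G_\lambda$ is needed.

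\begin{bigthm}\label{thm:ric}
Let $\mathcal M$ be a complete connected Riemannian manifold of non-negative Ricci curvature. There is a constant $C$, depending only on $\dim\mathcal M$, such that
$$
C^{-1}p_t(x,y)\le \frac{d}{t^{3/2}}\,e^{d^2/(4t)}\,G_{d^2/(4t^2)}(x,y)\le C\,p_t(x,y),\qquad 0<t\le d^2/4 .
$$
\end{bigthm}

Here $y$ may lie in the cut locus of $x$. We do not claim that (a) can be reversed at all times under (Q) alone. Nor do we obtain explicit bounds for carpets or general nested fractals, where sharp estimates of the Green function are missing.

Section \ref{sec:pre} fixes the setting and lists the known facts that we use. The three-times inequality is proved in Section \ref{sec:three}, and Theorems \ref{thm:red} and \ref{thm:ric} in Section \ref{sec:red}. Section \ref{sec:bnd} treats hitting times on the gaskets, and Section \ref{sec:proof} concludes the proof of Theorem \ref{thm:main}.

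\section{Preliminaries}\label{sec:pre}

The letters $c$ and $C$ stand for positive constants that may change from line to line. They depend only on the constants in (Q), or on $b$ and $\ell$. The relation $U\lesssim V$ means $U\le CV$, and $U\simeq V$ means $U\lesssim V\lesssim U$.

\subsection*{Qualitatively sharp bounds}
Let $(\mathcal X,d)$ be a metric space with a Borel measure $\mu$. We assume that the volumes $V(x,r)$ of balls are positive and finite, and that $V(x,2r)\le C_0V(x,r)$. Let $p_t(x,y)$ be a measurable symmetric kernel such that $p_{t+s}(x,y)=\int p_t(x,z)p_s(z,y)\,d\mu(z)$ for all $t,s>0$ and $x,y\in\mathcal X$. Fix $\b>1$ and define $N$ by \eqref{N}. Assumption (Q) means that, in addition,
\begin{equation}\tag{Q}
\frac{e^{-C_0N}}{C_0\,V(x,t^{1/\b})}\le p_t(x,y)\le\frac{C_0\,e^{-N/C_0}}{V(x,t^{1/\b})},\qquad x,y\in\mathcal X,\quad t>0 .
\end{equation}
Summing over dyadic annuli, one gets
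\begin{equation}\label{tail}
\int_{d(z,w)\ge As^{1/\b}}p_s(z,w)\,d\mu(w)\lesssim\exp\big(-cA^{\b/(\b-1)}\big),\qquad A\ge0 .
\end{equation}

\subsection*{Gaskets}
Let $e_1,\dots,e_b$ be the standard basis of $\mathbb R^b$ and $V_0=\{e_1,\dots,e_b\}$. A \emph{digit} is a vector $c\in\{0,1,2,\dots\}^b$ with $c_1+\dots+c_b=\ell-1$. Put $F_c(x)=(x+c)/\ell$. The gasket is the non-empty compact set satisfying $K=\bigcup_cF_c(K)$, and $\mu$ is its uniform self-similar probability measure.

Write $F=F_{c^1}\circ\dots\circ F_{c^n}$. The set $F(K)$ is called an \emph{$n$-cell}, and $F(e_i)$ is its $i$-th \emph{corner}. Two distinct $n$-cells can meet only in a common corner. The corners of all $n$-cells form a graph $V_n$, in which two points are adjacent when they lie in one $n$-cell. The points of $V_1$ are $v/\ell$, where $v$ has non-negative integer coordinates with sum $\ell$. The degree of $v/\ell$ is $(b-1)\mathfrak m(v)$, where $\mathfrak m(v)$ is the number of non-zero coordinates of $v$.

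On $V_n$ the geodesic distance $d$ is $\ell^{-n}$ times the graph distance, and it extends to $K$ by continuity. An \emph{address} of $x\in K$ is a sequence of digits $(c^k)_{k\ge1}$ such that $x$ lies in each of the corresponding $k$-cells. If $a_i^k$ is the $i$-th corner of this $k$-cell, then
\begin{equation}\label{dist}
d(x,a_i^k)=\sum_{l>k}\big(\ell-1-c^l_i\big)\,\ell^{-l}\le\ell^{-k}.
\end{equation}
Indeed, the sum is the difference of the $i$-th coordinates of $a_i^k$ and $x$, and no edge changes a coordinate by more than its length. Conversely, $a_i^l$ is joined to $a_i^{l-1}$ by $\ell-1-c_i^l$ edges of $V_l$.

\subsection*{Brownian motion}
Start simple random walk on $V_1$ at $e_1$, and count the steps needed to reach another point of $V_0$. Let $f$ be the generating function of this number and $\tau=f'(1)$. Then $\b=\log\tau/\log\ell$, and $\ell^\a$ is the number of digits. We use the following standard facts about the Brownian motion $(X_t)$ on $K$, see \cite{BP,Ku1,BH,Ba}.

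\begin{proposition}\label{prop:known}
The process $(X_t)$ is a $\mu$-symmetric diffusion with a continuous transition density $p_t(x,y)$, and it has the following properties.
\begin{itemize}
\item[(i)] One has $\b\ge2$, $\a<\b$ and $V(x,r)\simeq\min(r,1)^\a$, and {\rm(Q)} holds.
\item[(ii)] Let $X_0=v\in V_n$. The first visit to $V_n\setminus\{v\}$ takes place at a uniformly distributed neighbor of $v$. Its time is independent of its place and has the law of $\tau^{-n}T$.
\end{itemize}
\end{proposition}

Let $\phi(\lambda)=\mathbb E\,e^{-\lambda T}$. By (ii),
\begin{equation}\label{poinc}
\phi(\tau\lambda)=f\big(\phi(\lambda)\big).
\end{equation}
Together with the normalization $\mathbb E\,T=1$, this determines $\phi$ and hence $\Lambda$. For the classical gasket, $f(z)=z^2/(4-3z)$ and $\tau=5$.

Let $T_E$ be the first entrance time into a set $E$, and put $H_\lambda(x,y)=\mathbb E_x\exp(-\lambda T_{\{y\}})$. Since $\a<\b$, the Green function is finite and continuous. The strong Markov property gives
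\begin{equation}\label{super}
G_\lambda(x,y)=H_\lambda(x,y)\,G_\lambda(y,y),\qquad H_\lambda(x,z)\ge H_\lambda(x,y)\,H_\lambda(y,z).
\end{equation}
For $\lambda\ge1$, integration of (Q) shows that $G_\lambda(x,y)\simeq\lambda^{\a/\b-1}$ when $d(x,y)\lesssim\lambda^{-1/\b}$. Hence, for $\lambda\ge1$,
\begin{gather}
G_\lambda(x,y)\simeq\lambda^{\a/\b-1}H_\lambda(x,y),\qquad H_\lambda(x,y)\simeq H_\lambda(y,x),\label{GH}\\
H_\lambda(x,y)\simeq1\qquad\text{if}\quad d(x,y)\lesssim\lambda^{-1/\b}.\label{near}
\end{gather}

\subsection*{The factor $J_\lambda$}
For each $i$ we define weights $w_i(c)$ of the digits, by downward induction on $c_i$. Set $w_i((\ell-1)e_i)=1$. If $c$ has $s\ge1$ indices $j\ne i$ with $c_j>0$, set
\begin{equation}\label{w}
w_i(c)=\frac2{s+1}\sum_{j\ne i,\ c_j>0}w_i(c-e_j+e_i).
\end{equation}
Then $w_i(c)\ge1$, and all the weights equal $1$ when $\ell=2$.

Let $x\ne y$, and fix any addresses $(c^k)$ of $x$ and $(\tilde c^{\,k})$ of $y$. Let $m$ be the first index at which they differ. Denote by $a_i$ and $\tilde a_j$ the corners of the two corresponding $m$-cells, and put
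$$
d_{ij}=d(x,a_i)+d(a_i,\tilde a_j)+d(\tilde a_j,y).
$$
A path from $x$ to $y$ passes through some $a_i$ and then through some $\tilde a_j$, so $\min d_{ij}=d(x,y)$. With $n=\lfloor\log_\tau\lambda\rfloor$, we define
\begin{equation}\label{J}
J_\lambda(x,y)=\sum_{i,j=1}^bW_{ij}\,e^{-\Lambda(\lambda)[d_{ij}-d(x,y)]},\qquad
W_{ij}=\prod_{m<k\le n}w_i(c^k)\,w_j(\tilde c^{\,k}).
\end{equation}
An empty product is $1$. Notice that $J_\lambda\ge1$.

\section{Three-times inequality}\label{sec:three}

In the off-diagonal region, $\log p_t$ changes by a bounded amount over times of order $t/N$. The next theorem gives one-sided control of its second differences over the much longer times of order $t/\sqrt N$.

\begin{theorem}\label{thm:three}
Assume {\rm(Q)}. For all $x,y\in\mathcal X$, $t>0$ and $0\le h\le t/2$,
$$
p_t(x,y)^2\le C\exp\Big(CN\,\frac{h^2}{t^2}\Big)\,p_{t-h}(x,y)\,p_{t+h}(x,y).
$$
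\end{theorem}

We will extract a binomial distribution from the semigroup. A similar device is used for sums of independent random variables, see \cite{DMc}.

\begin{proof}
By (Q) and doubling, $p_t^2\le Ce^{CN}p_{t-h}\,p_{t+h}$. We may therefore assume that $N$ exceeds a large constant and that $h/t$ is positive and below a small constant. Put
$$
m=\lceil N\rceil,\qquad\delta=\frac t{2m},\qquad j=\Big\lceil\frac h\delta\Big\rceil,\qquad\delta_\pm=\delta\pm\frac h{2j}\in\Big[\frac\delta2,\frac{3\delta}2\Big].
$$
Split the kernels at the times $\delta_\pm$ into non-negative parts:
$$
p_{\delta_\pm}=R+S_\pm,\qquad R=\min\big(p_{\delta_+},p_{\delta_-}\big).
$$
For a word $\omega$ of length $2m$ in the letters $R,S_+,S_-$, let $a_\omega\ge0$ be the value at $(x,y)$ of the composition of these kernels. Let $r_\pm=r_\pm(\omega)$ be $m$ minus the number of letters $S_\pm$. Then $\omega$ contains $r_++r_-$ letters $R$.

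Any composition of $m+i$ kernels $p_{\delta_+}$ and $m-i$ kernels $p_{\delta_-}$ equals $p_{t+ih/j}$. We sum over all orderings and expand. A word $\omega$ then arises once for each choice of $r_++i$ of its letters $R$ as those coming from $p_{\delta_+}$. Thus
\begin{equation}\label{binom}
\binom{2m}{m+i}\,p_{t+ih/j}(x,y)=\sum_\omega a_\omega\binom{r_++r_-}{r_++i},\qquad|i|\le m,
\end{equation}
where binomial coefficients out of range are $0$.

We claim that there is a constant $\varepsilon\in(0,1)$ for which
\begin{equation}\label{good}
\frac12\binom{2m}m\,p_t(x,y)\le\sum_{\omega:\ r_+,r_-\ge\varepsilon m/4}a_\omega\binom{r_++r_-}{r_+}.
\end{equation}
Fix an ordering $s_1,\dots,s_{2m}$ of $m$ times $\delta_+$ and $m$ times $\delta_-$. Let $z_0=x$ and $z_{2m}=y$, and choose $z_1,\dots,z_{2m-1}$ at random with the density
$$
p_t(x,y)^{-1}\prod_{l=1}^{2m}p_{s_l}(z_{l-1},z_l).
$$
Given these points, mark the steps independently, the $l$-th one with probability $(R/p_{s_l})(z_{l-1},z_l)$. Write $R$ for a marked step and $S_\pm$ for an unmarked step of duration $\delta_\pm$. Each word $\omega$ compatible with the ordering then has probability $a_\omega/p_t(x,y)$, and $r_\pm$ is the number of marked steps of duration $\delta_\pm$. So \eqref{good} will follow if $r_+,r_-\ge\varepsilon m/4$ with probability at least $1/2$.

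Call a step \emph{long} if $d(z_{l-1},z_l)>A\delta^{1/\b}$, and \emph{short} otherwise. Since $t=2m\delta$ and $N\le m$, symmetry, (Q) and doubling give
$$
\sup_z p_{s_{2m}}(z,y)\lesssim V\big(y,\delta^{1/\b}\big)^{-1}\le e^{Cm}p_t(x,y).
$$
We use this for the last step, and then integrate in $z_{2m-1},\dots,z_1$ by means of \eqref{tail}. The probability that at least $m/4$ of the first $2m-1$ steps are long is thus at most
$$
2^{2m}\,C^{2m}\exp\big(-cA^{\b/(\b-1)}m/4\big).
$$
Fix $A$ so large that this is below $1/4$. Outside this event there are at least $m/2$ short steps of each duration. By (Q) and doubling, a short step is marked with probability at least $\varepsilon=\varepsilon(A)>0$. Given such points, each $r_\pm$ is therefore a sum of independent Bernoulli variables with total mean at least $\varepsilon m/2$. By Chebyshev's inequality, it falls below $\varepsilon m/4$ with probability at most $8/(\varepsilon m)$. This is less than $1/8$ because $N$ is large, and \eqref{good} follows.

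Since $j\le1+2mh/t$, we may assume that $j\le\varepsilon m/8$. For $r\ge\varepsilon m/4$ we then have
$$
\frac{(r+j)!\,(r-j)!}{r!^2}=\prod_{l=1}^j\frac{r+l}{r-j+l}\le e^{2j^2/r}\le e^{8j^2/(\varepsilon m)}.
$$
Applying this with $r=r_+$ and $r=r_-$, we get for the words in \eqref{good}
$$
\binom{r_++r_-}{r_+}\le e^{8j^2/(\varepsilon m)}\binom{r_++r_-}{r_++j}^{1/2}\binom{r_++r_-}{r_+-j}^{1/2}.
$$
Insert this in \eqref{good}. The Cauchy--Schwarz inequality and \eqref{binom} with $i=\pm j$ give
$$
\frac12\binom{2m}m\,p_t(x,y)\le e^{8j^2/(\varepsilon m)}\binom{2m}{m+j}\sqrt{p_{t+h}(x,y)\,p_{t-h}(x,y)} .
$$
It remains to note that $\binom{2m}{m+j}\le\binom{2m}m$ and $j^2/m\lesssim1+Nh^2/t^2$.
\end{proof}

\section{Reduction to the Green function}\label{sec:red}

In this section $x$ and $y$ are fixed and often omitted. For $x\ne y$, doubling and (Q) give
\begin{equation}\label{Vd}
V(x,d)\,p_s\lesssim e^{-cN_s}\quad(s>0),\qquad V(x,d)\,p_s\gtrsim e^{-CN_s}\quad(0<s\le d^\b).
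\end{equation}
In particular $G_\lambda<\infty$, and $\pi_\lambda(s)=e^{-\lambda s}p_s/G_\lambda$ is a probability density on $(0,\infty)$. The inequality of Theorem \ref{thm:three} is unchanged when $p_s$ is multiplied by $e^{-\lambda s}$.

\begin{proof}[Proof of Theorem \ref{thm:red}]
(a) Let $F(s)=e^{-\lambda s}p_s$. For $0\le h\le\sigma/2$, Theorem \ref{thm:three} gives
$$
F(t)\lesssim F(t-h)+F(t+h).
$$
Integrating in $h$, we obtain $\sigma F(t)\lesssim G_\lambda$.

(b) Condition \eqref{stat} says that $\int e^{\pm(s-t)/\sigma}\pi_\lambda(s)\,ds\le B$. With $A=\log(4B)$, the interval $|s-t|\le A\sigma$ therefore carries at least half of the mass of $\pi_\lambda$. So it contains a point $s_0$ with $\pi_\lambda(s_0)\ge1/(4A\sigma)$.

Choose $N_B$ so that $A\sigma\le t/4$. Then $s_1=2s_0-t$ lies in $[t/2,3t/2]$, and (a) gives $\pi_\lambda(s_1)\lesssim1/\sigma$. Apply Theorem \ref{thm:three} at the time $s_0$ with $h=|s_0-t|$:
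$$
(4A\sigma)^{-2}\le\pi_\lambda(s_0)^2\le Ce^{CA^2}\pi_\lambda(t)\,\pi_\lambda(s_1)\le Ce^{CA^2}\pi_\lambda(t)/\sigma .
$$
Hence $\pi_\lambda(t)\ge c_B/\sigma$, which is the assertion.

(c) The function $\Phi(\lambda)=-\log\big[d^{-\b}V(x,d)\,G_\lambda\big]$ is concave. Indeed, $\Phi'(\lambda)$ is the mean of $\pi_\lambda$ and $-\Phi''(\lambda)$ is its variance. The minimum over $s$ of $\lambda s+N_s$ is comparable to $d\lambda^{1/\b}$, and it is attained at $s\simeq d\lambda^{1/\b-1}$. So \eqref{Vd} gives $\Phi(\lambda)\simeq d\lambda^{1/\b}$ whenever $d\lambda^{1/\b}$ is large. Comparing $\Phi'(\lambda)$ with the slopes over $[\lambda/2,\lambda]$ and $[\lambda,C\lambda]$, we get $\Phi'(\lambda)\simeq d\lambda^{1/\b-1}$.

Put $N_0=N_{t_0}$ and $\lambda_0=N_0/t_0$, so that $d\lambda_0^{1/\b}=N_0$. Then $\Phi'\simeq t_0$ on $[\lambda_0/2,3\lambda_0]$. Choose $\kappa\simeq\lambda_0/\sqrt{N_0}$ larger than $1/\sigma$ for all times $t\in\Phi'([\lambda_0,2\lambda_0])$. Since $N_0$ is large, $\kappa\le\lambda_0/2$. Now
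$$
\int_{\lambda_0}^{2\lambda_0}\big[\Phi'(\lambda-\kappa)-\Phi'(\lambda+\kappa)\big]\,d\lambda\le2\kappa\,\Phi'(\lambda_0/2)\simeq\frac{\lambda_0}\kappa .
$$
So the integrand is at most $C/\kappa$ on a set $E\subset[\lambda_0,2\lambda_0]$ of measure at least $\lambda_0/2$. For $\lambda\in E$, $t=\Phi'(\lambda)$ and $|\nu-\lambda|\le\kappa$ we get
$$
\log\frac{e^{\nu t}G_\nu}{e^{\lambda t}G_\lambda}=\int_\lambda^\nu\big[\Phi'(\lambda)-\Phi'(u)\big]\,du\le C .
$$
By (b), $p_t\gtrsim\mathcal S_t$ for all $t\in\Phi'(E)$. Finally, (a) shows that $\pi_\lambda\lesssim1/\sigma$ within distance $\sigma/2$ of the mean. Hence $-\Phi''(\lambda)\gtrsim\sigma^2\simeq t_0/\lambda_0$, and $\Phi'(E)$ has measure at least $c\,t_0$.
\end{proof}

\begin{remark}
Let $\b=2$, and suppose that $G_\lambda\simeq a(\lambda)e^{-\sqrt\lambda\,d}$ for $\sqrt\lambda\,d\ge1$, where $a(\nu)\simeq a(\lambda)$ for $\nu\simeq\lambda$. Since $\nu t-\sqrt\nu\,d=t\big(\sqrt\nu-d/(2t)\big)^2-d^2/(4t)$, condition \eqref{stat} holds at $\lambda=d^2/(4t^2)$ for large $N$. Thus $p_t\simeq d\,t^{-3/2}a\big(d^2/(4t^2)\big)e^{-d^2/(4t)}$ for such $N$. In the Jacobi setting of \cite{NSS2}, the required input is an estimate for solutions of an ordinary differential equation.
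\end{remark}

Theorem \ref{thm:ric} depends on the next lemma. Its proof combines the function $u\log(M/u)$ of Hamilton \cite{Ham} with conservation of energy along the Brownian bridge, cf.\ \cite{Co}. From \cite{LY} we use that (Q) holds on $\mathcal M$ with $\b=2$ and constants depending only on $D=\dim\mathcal M$. We also use the Harnack inequality
\begin{equation}\label{LY}
p_\epsilon(x,x)\le(t/\epsilon)^{D/2}\,e^{d^2/(4(t-\epsilon))}\,p_t(x,y),\qquad0<\epsilon<t .
\end{equation}

\begin{lemma}\label{lem:der}
On $\mathcal M$ one has $\big|\,t\,\partial_t\log p_t(x,y)-N/4\,\big|\lesssim\sqrt N$ whenever $N=d^2/t\ge4$.
\end{lemma}

\begin{proof}
Let $\epsilon=t/N$, $u_s=p_s(x,\cdot)$ and $v_s=p_{t-s}(y,\cdot)$. For $0<s<t$, consider the probability measure $dm_s=u_sv_s\,d\mu/p_t$ and the vector fields $U=\nabla\log u_s$ and $Y=\nabla\log v_s$. For a function $\psi$ of time and space, write
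$$
\langle\psi\rangle=\int_\epsilon^{t-\epsilon}\!\!\int\psi\,dm_s\,ds .
$$
Since $\partial_tp_t=-\int\nabla u_s\cdot\nabla v_s\,d\mu$ for every $s$, we have
\begin{equation}\label{energy}
2(t-2\epsilon)\,\partial_t\log p_t=-2\langle U\cdot Y\rangle=\langle|Y-U|^2\rangle-\langle|U|^2+|Y|^2\rangle\le\langle|U|^2+|Y|^2\rangle .
\end{equation}

Let $M=\sup u_\epsilon$. For $s\ge\epsilon$ the function $\psi_s=u_s\log(M/u_s)$ is non-negative and satisfies $(\partial_s-\Delta)\psi=|\nabla u|^2/u$. By the maximum principle on an exhaustion of $\mathcal M$, it dominates the heat potential of the right-hand side. At the point $(t,y)$ this gives $\langle|U|^2\rangle\le\log(M/p_t)$. Now $M\lesssim p_\epsilon(x,x)$ by (Q). Using \eqref{LY}, and then interchanging $x$ and $y$, we get
\begin{equation}\label{UY}
\langle|U|^2+|Y|^2\rangle\le N/2+C\log N .
\end{equation}

Next let $\chi=\min(d(x,\cdot),d)$, a bounded $1$-Lipschitz function. Then
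$$
\frac d{ds}\int\chi\,dm_s=\int\nabla\chi\cdot(Y-U)\,dm_s .
$$
By (Q), $v_\epsilon\le e^{CN}p_t$. So \eqref{tail} shows that $m_\epsilon$ gives mass at most $e^{-N}$ to the set $\{d(x,\cdot)>A\sqrt t\}$, if $A$ is a large constant. Hence $\int\chi\,dm_\epsilon\lesssim\sqrt t$. In the same way, $\int\chi\,dm_{t-\epsilon}\ge d-C\sqrt t$. The Cauchy--Schwarz inequality now yields
$$
\langle|Y-U|^2\rangle\ge(d-C\sqrt t)_+^2/t\ge N-C\sqrt N .
$$
Together with \eqref{energy} and \eqref{UY}, this shows that $2(1-2/N)\,t\,\partial_t\log p_t=N/2+O(\sqrt N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ric}]
Let $\lambda=d^2/(4t^2)$. Since $1/\sigma\simeq d/t^{3/2}$, the left inequality follows from Theorem \ref{thm:red}\,(a). For the right one, put $a(s)=p_s\,e^{d^2/(4s)}$ and $\xi=\sqrt N\,|s-t|/\sqrt{st}$. Then
$$
\frac{e^{-\lambda s}p_s}{e^{-\lambda t}p_t}=\frac{a(s)}{a(t)}\,e^{-\xi^2/4}.
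$$
For $s\le d^2/4$, Lemma \ref{lem:der} gives
$$
|\log a(s)-\log a(t)|\lesssim d\,|s^{-1/2}-t^{-1/2}|\le\xi .
$$
For $s\ge d^2/4$ one has $a(s)\lesssim a(d^2/4)$ by (Q), and $\xi$ increases with $s$. So the ratio above is at most $Ce^{-\xi^2/8}$ for all $s>0$. Finally, $\xi^2\ge N(s-t)^2/(2t^2)$ for $s\le2t$ and $\xi^2\ge Ns/(4t)$ for $s\ge2t$. Integration in $s$ gives $G_\lambda\lesssim\sigma e^{-\lambda t}p_t$.
\end{proof}

\section{Preliminaries for the proof of Theorem \ref{thm:main}}\label{sec:bnd}

We return to the gasket $K$ and put $g(\lambda)=\phi(\lambda)/(2b-2)$.

\subsection*{The exponent}
The next lemma is the classical B\"ottcher construction, familiar from branching processes, cf.\ \cite{BiBi,FW}. We need the precise error term in \eqref{g}.

\begin{lemma}\label{lem:Lambda}
The limit $\Lambda$ in \eqref{Lambda} exists. It is real analytic and strictly concave on $(0,\infty)$, and $\Lambda(\tau\lambda)=\ell\Lambda(\lambda)$. For all $\lambda>0$,
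\begin{gather}
g(\lambda)\le e^{-\Lambda(\lambda)}\le g(\lambda)\,e^{Cg(\lambda)},\label{g}\\
\Lambda(\lambda)\simeq\lambda^{1/\b},\qquad\Lambda'(\lambda)\simeq\lambda^{1/\b-1},\qquad|\Lambda''(\lambda)|\lesssim\lambda^{1/\b-2}.\label{der}
\end{gather}
\end{lemma}

\begin{proof}
A shortest walk in $V_1$ between two points of $V_0$ has $\ell$ steps and follows a side of the simplex. The inner vertices of a side have degree $2b-2$. So the series $f(z)$ starts with the term $(2b-2)^{1-\ell}z^\ell$, and \eqref{poinc} becomes
$$
g(\tau\lambda)=g(\lambda)^\ell\,P\big(g(\lambda)\big).
$$
Here $P$ is a power series with non-negative coefficients and $P(0)=1$, convergent at $1/(2b-2)$. Iterating, we see that the limit exists and that
$$
\Lambda(\lambda)=-\log g(\lambda)-\sum_{k\ge0}\ell^{-k-1}\log P\big(g(\tau^k\lambda)\big).
$$
Since $g$ decreases and $0\le\log P(g)\le Cg$, this proves \eqref{g}. The scaling relation is clear from the definition.

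For complex $\lambda$ with large real part, $|g(\tau^k\lambda)|\le g(\Re\lambda)$ is small and the series converges uniformly. Thus $\Lambda$ is real analytic for large $\lambda$, and by scaling for all $\lambda>0$. It is concave because $-\log\phi$ is concave, and it tends to infinity by \eqref{g}. Hence $\Lambda'>0$. Scaling now gives $\Lambda>0$ and \eqref{der}. An analytic concave function that is not affine is strictly concave.
\end{proof}

\subsection*{Crossing one cell}
Run simple random walk on $V_1$ from the point $v/\ell$, and let $\varkappa\ge0$ be the time of its first visit to $V_0$. For $0<g\le1/(2b-2)$ define
$$
u_i(v;g)=\mathbb E\Big[\big((2b-2)g\big)^{\varkappa}\,;\ \text{the walk is at }e_i\text{ at time }\varkappa\Big].
$$

\begin{lemma}\label{lem:u}
For every digit $c$ and all $j\ne i$,
$$
w_i(c)\,g^{\ell-1-c_i}\le u_i(c+e_i;g)\le(1+Cg)\,w_i(c)\,g^{\ell-1-c_i},\qquad u_i(c+e_j;g)\le Cg^{\ell-c_i}.
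$$
Moreover, $u_i(c+e_j;g)=0$ if $c=(\ell-1)e_j$.
\end{lemma}

\begin{proof}
Each step changes $v_i$ by at most $1$, so at least $\ell-v_i$ steps are needed to reach $e_i$. Walks with at least $q$ steps contribute at most $((2b-2)g)^q$ in total. This gives the bound for $c+e_j$.

A step from $v/\ell$ to a given neighbor has the weight $2g/\mathfrak m(v)$. Along a shortest walk from $(c+e_i)/\ell$ to $e_i$, every step adds $e_i-e_j$ to $v$, for some $j\ne i$ with $v_j>0$. Such a walk meets no other point of $V_0$. Since $\mathfrak m(c+e_i)=s+1$ in the notation of \eqref{w}, the shortest walks contribute exactly $w_i(c)g^{\ell-1-c_i}$. The longer ones contribute at most $Cg^{\ell-c_i}$.

If $c=(\ell-1)e_j$, the walk from $(c+e_j)/\ell$ starts at $e_j\in V_0$, and the last claim follows.
\end{proof}

\subsection*{Reaching a corner}
We now combine the successive levels, in the spirit of the cell-by-cell analysis of the resolvent in \cite{IPRRS,Ro}. The losses at the various levels must have a bounded product.

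Let $\lambda\ge1$, $n=\lfloor\log_\tau\lambda\rfloor$ and $\Lambda=\Lambda(\lambda)$. Fix $x\in K$ with address $(c^k)$, and let $a_i^k$ be as in \eqref{dist}. For $0\le k\le n$ put
\begin{gather*}
h_i^k=\mathbb E_x\big[e^{-\lambda T_{V_k}};\,X_{T_{V_k}}=a_i^k\big],\\
W_i^k=\prod_{k<l\le n}w_i(c^l),\qquad\Xi_i^k=W_i^k\,e^{-\Lambda\,d(x,a_i^k)}.
\end{gather*}

\begin{lemma}\label{lem:corner}
Uniformly in $x$, $\lambda\ge1$ and $0\le k\le n$,
$$
h_i^k\lesssim\Xi_i^k\lesssim H_\lambda(x,a_i^k)\qquad\text{and}\qquad W_i^k\lesssim\big[1+\Lambda\,d(x,a_i^k)\big]^C .
$$
\end{lemma}

\begin{proof}
Write $g_k=g(\tau^{-k}\lambda)$ and $\Lambda_k=\ell^{-k}\Lambda=\Lambda(\tau^{-k}\lambda)$. Then $\Lambda_k\simeq\ell^{n-k}$, so \eqref{g} implies
\begin{equation}\label{sum1}
\sum_{k\le n}g_k\lesssim1 .
\end{equation}

Call an index $l$ \emph{$j$-active} if $c^l\ne(\ell-1)e_j$. Suppose that exactly $r\ge1$ indices in $(k,n]$ are $j$-active. Only these contribute to $W_j^k$, and the smallest of them is at most $n-r+1$. With \eqref{dist} we get
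$$
W_j^k\le C^r,\qquad\Lambda\,d(x,a_j^k)\gtrsim\ell^{\,r}.
$$
For $r=0$ one has $W_j^k=1$. This proves the bound for $W^k_i$. Moreover, distinct $j$-active indices $k\le n$ give distinct values of $r$. Therefore
\begin{equation}\label{sum2}
\sum_{k\le n,\ k\ j\text{-active}}\Xi_j^k\le1+\sum_{r\ge1}C^re^{-c\ell^r}\lesssim1 .
\end{equation}
From \eqref{dist} we also have, for $1\le k\le n$,
\begin{equation}\label{Xi}
\Xi_i^{k-1}=\Xi_i^k\,w_i(c^k)\,e^{-\Lambda_k(\ell-1-c_i^k)}\ge e^{-\Lambda_k(\ell-c_i^k)}.
\end{equation}

We now estimate $h_i^k$. The first point of $V_k$ visited from $x$ is one of the $a_j^k$. From there until the time $T_{V_{k-1}}$, the walk on $V_k$ stays in one $(k-1)$-cell, whose graph is a copy of $V_1$. By Proposition \ref{prop:known}\,(ii),
$$
h_i^{k-1}=\sum_{j=1}^bh_j^k\;u_i(c^k+e_j;g_k).
$$
Let $\eta_k=\max_ih_i^k/\Xi_i^k$. We apply Lemma \ref{lem:u} and the inequality $g_k\le e^{-\Lambda_k}$. For the term $j=i$ we use the identity in \eqref{Xi}, and for the other terms the inequality there. The result is
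$$
\eta_{k-1}\le\eta_k\Big(1+Cg_k+C\sum_{j:\ k\ j\text{-active}}\Xi_j^k\Big).
$$
Since $\eta_n\le e^{\Lambda_n}\lesssim1$, it follows from \eqref{sum1} and \eqref{sum2} that $\eta_k\lesssim1$ for all $k$.

For the lower bound, Lemma \ref{lem:u}, \eqref{g} and \eqref{Xi} give
$$
H_\lambda(a_i^l,a_i^{l-1})\ge u_i(c^l+e_i;g_l)\ge e^{-Cg_l}\,\Xi_i^{l-1}/\Xi_i^l,\qquad1\le l\le n .
$$
Also $H_\lambda(x,a_i^n)\simeq1$ by \eqref{near}. Multiplying these bounds and using \eqref{super} and \eqref{sum1}, we obtain $H_\lambda(x,a_i^k)\gtrsim\Xi_i^k/\Xi_i^n\ge\Xi_i^k$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The case $x=y$ is contained in \eqref{BP}. Let $x\ne y$ and $0<t\le1$. We use the notation of \eqref{J} and write $\epsilon_{ij}=d_{ij}-d\ge0$.

\subsection*{STEP 1: The Green function}
We show that
\begin{equation}\label{green}
G_\lambda(x,y)\simeq\lambda^{\a/\b-1}\,J_\lambda(x,y)\,e^{-\Lambda(\lambda)\,d},\qquad\lambda\ge1 .
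\end{equation}
By \eqref{GH}, this amounts to $H_\lambda(x,y)\simeq\sum_{i,j}W_{ij}\,e^{-\Lambda d_{ij}}$, where $\Lambda=\Lambda(\lambda)$. If $m>n$, then $W_{ij}=1$ and $d_{ij}\lesssim\ell^{-n}\simeq\lambda^{-1/\b}$. Both sides are then comparable to $1$, by \eqref{near} and \eqref{der}.

Let $m\le n$. The points $a_i$ and $\tilde a_j$ lie in one $(m-1)$-cell, so their distance $q$ in the graph $V_m$ is at most $2\ell$. Proposition \ref{prop:known}\,(ii) shows that
$$
\big(b^{-2}\phi(\tau^{-m}\lambda)\big)^q\le H_\lambda(a_i,\tilde a_j)\le\phi(\tau^{-m}\lambda)^q .
$$
By \eqref{g}, we conclude that $H_\lambda(a_i,\tilde a_j)\simeq e^{-\Lambda\,d(a_i,\tilde a_j)}$.

Started at $x$, the process cannot visit $y$ before it visits $V_m$. Thus
$$
H_\lambda(x,y)=\sum_ih_i^m\,H_\lambda(a_i,y).
$$
Similarly $H_\lambda(y,a_i)=\sum_j\tilde h_j^m\,H_\lambda(\tilde a_j,a_i)$, where $\tilde h_j^m$ is defined with $y$ in place of $x$. In view of \eqref{super} and the symmetry in \eqref{GH},
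$$
\max_{i,j}H_\lambda(x,a_i)\,H_\lambda(a_i,\tilde a_j)\,H_\lambda(y,\tilde a_j)\lesssim H_\lambda(x,y)\lesssim\sum_{i,j}h_i^m\,H_\lambda(a_i,\tilde a_j)\,\tilde h_j^m .
$$
Lemma \ref{lem:corner}, applied to $x$ and to $y$, now gives \eqref{green}.

\subsection*{STEP 2: Bounded $N$}
From now on $\lambda$ is the solution of $\Lambda'(\lambda)=t/d$, which exists and is unique by Lemma \ref{lem:Lambda}. By concavity and \eqref{der},
\begin{equation}\label{saddle}
tL(d/t)=d\,\Lambda(\lambda)-\lambda t,\qquad\lambda\simeq N/t,\qquad d\,\Lambda(\lambda)\simeq N .
\end{equation}
Lemma \ref{lem:corner} gives
\begin{equation}\label{Wpol}
W_{ij}\lesssim\big[1+\Lambda(\lambda)\,d_{ij}\big]^C\lesssim\big[1+N+\Lambda(\lambda)\,\epsilon_{ij}\big]^C ,
\end{equation}
and this is trivially true if $m>n$.

Suppose that $N$ is bounded by a constant. Then \eqref{Wpol} shows that $J_\lambda\simeq1$, and $0\le tL(d/t)\lesssim1$ by \eqref{saddle}. Hence $Z_t(x,y)\simeq t^{-\a/\b}$, and the theorem follows from \eqref{BP}.

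\subsection*{STEP 3: Large $N$}
We verify \eqref{stat}. Let $\nu=\lambda\pm1/\sigma$. Then $|\nu-\lambda|\simeq\lambda/\sqrt N$. For large $N$ we therefore have $2\lambda\ge\nu\ge\lambda/2\ge1$, and \eqref{green} applies to both $\lambda$ and $\nu$. Since $d\,\Lambda'(\lambda)=t$, Taylor's formula and \eqref{der} give
$$
\big|\,[\nu t-d\,\Lambda(\nu)]-[\lambda t-d\,\Lambda(\lambda)]\,\big|\lesssim d\,\lambda^{1/\b-2}\,\frac{\lambda^2}N\lesssim1 .
$$

It remains to see that $J_\nu\lesssim J_\lambda$. Replacing $\lambda$ by $\nu$ changes $n$ by at most $1$, and so changes each $W_{ij}$ by a bounded factor. Moreover,
$$
|\Lambda(\nu)-\Lambda(\lambda)|\lesssim\Lambda(\lambda)/\sqrt N .
$$
Hence the terms of $J_\nu$ with $\Lambda(\lambda)\epsilon_{ij}\le\sqrt N$ are comparable to the corresponding terms of $J_\lambda$. By \eqref{Wpol}, each remaining term of $J_\nu$ is at most
$$
C\big[\Lambda(\lambda)\epsilon_{ij}\big]^{C}e^{-\Lambda(\lambda)\epsilon_{ij}/2}\lesssim1\le J_\lambda .
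$$
Thus \eqref{stat} holds for all large $N$, with $B$ depending only on $b$ and $\ell$.

Parts (a) and (b) of Theorem \ref{thm:red}, followed by \eqref{green} and \eqref{saddle}, now yield
$$
p_t(x,y)\simeq\frac{\sqrt N}t\,e^{\lambda t}G_\lambda(x,y)\simeq\frac{\sqrt N}t\Big(\frac Nt\Big)^{\a/\b-1}J_\lambda(x,y)\,e^{-tL(d/t)}\simeq Z_t(x,y).
$$
This completes the proof of Theorem \ref{thm:main}. \qed

\begin{remark}
The factor $J_\lambda$ cannot be omitted in general. Take $b=\ell=3$, $x=(1/2,1/2,0)$ and $y=e_3$. All digits of $x$ are $(1,1,0)$, and all digits of $y$ are $(0,0,2)$. Among their weights only $w_3(1,1,0)=4/3$ differs from $1$, and $d_{33}=d(x,y)=1$. Hence
$$
J_\lambda(x,y)\simeq(4/3)^n\simeq N^{\log(4/3)/\log3}.
$$
This extra power reflects the many geodesics from $x$ to $y$. It is analogous to the antipodal factor in the bounds for the sphere and for the Jacobi heat kernel in \cite{NSS1,NSS2}.
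\end{remark}

\end{document}
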